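# Joint diffusion of Lorentz disks and Fourier's law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ hard disks of fixed diameter which move in a long channel of periodic convex scatterers and collide elastically with each other. The dynamics is purely Newtonian. In the diffusive limit, positions and energies converge to an explicit Markov process: Brownian particles that redistribute their energy whenever two of them meet. If then $N\to\infty$, the gas is in local equilibrium, and its density and temperature solve a nonlinear diffusion system which contains Fourier's law.

**Note:** EED stands for Energy Exchange Diffusion (cf. subsection 2.1.2).

## 1. Introduction

A point particle in a periodic Lorentz gas with finite horizon is asymptotically Brownian (cf. [BS81], [BSC91]). Independent particles of this kind obey linear diffusion laws (cf. [DN16]). Each keeps its speed, however, so no local temperature develops (cf. [DD99]). Energy is transferred once the points are replaced by disks. Pajor-Gyulai and Szász [PSz12] observed that this changes the diffusive limit already for two disks, and they found the limit for a stochastic imitation of the planar system. They left the mechanical system open and pointed out that their argument fails in one dimension.

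Behind this question lies the derivation of Fourier's law from Hamiltonian mechanics. Gaspard and Gilbert [GG08] proposed two steps: derive a Markov process from the mechanics, then take its hydrodynamic limit. The first step has been studied for vanishing coupling [DL11] and for rare collisions [BGNST17]. Peng, Deng and Zou [PDZ26] recently carried out both steps for a ball–piston chain between stochastic baths, with the size of the contact region tending to zero. For hard spheres, the heat equation for small temperature variations has been reached through the Boltzmann equation (cf. [BGS17], [DHM25]). In these works the interaction is weak, or repeated collisions of the same pair in quick succession disappear in the limit.

Here we carry out both steps for Lorentz disks whose scatterers and diameter are kept *fixed*. The disks move in a channel, so the macroscopic picture is one-dimensional. Two disks that meet collide an unbounded number of times, and nothing like molecular chaos holds for these collisions. Theorem 1 gives the joint diffusive limit for every $N$. Theorem 2 gives local equilibrium and nonlinear transport equations, for temperature variations of any size. The length of the channel tends to infinity before $N$ does, so the gas is dilute.

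We assume no mixing or ergodicity of the interacting billiard. Instead we show that extremely small random kicks do not alter its statistics, and that the fixed scatterers amplify these kicks. Proving stability under noise by shadowing is a classical idea (cf. [OW91]). The closest result to our Theorem 3 is Lemma A of [PDZ26], which compares trajectories with the same endpoints before and after a small phase translation.

Subsections 2.1–2.2 give the model and the results. Subsection 2.3 states three auxiliary theorems and outlines the argument. Section 3 proves a local limit theorem, and sections 4 and 5 prove Theorems 1 and 2. Section 6 collects remarks. The appendix quotes the facts we need about one Lorentz particle and proves the two geometric theorems.

## 2. The Model. Main results. Methods

### 2.1. The Model

#### 2.1.1. Lorentz disks in a channel

Let $Q\subset\mathbb R^2$ be the complement of a $\mathbb Z^2$-periodic family of convex scatterers. Let $\phi_s$ be the unit speed billiard flow of points $z=(q,\omega)\in Q\times S^1$. Its Liouville measure $\nu$ is normalized so that $M=(Q/\mathbb Z^2)\times S^1$ has mass one.

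The channel is $Q/(L\mathbb Z\times H\mathbb Z)$. The centers $q_1,\dots,q_N$ of disks of unit mass and diameter $\varepsilon$ move in it with velocities $v_i$ and are reflected at $\partial Q$. (The physical obstacles are thus the scatterers shrunk by $\varepsilon/2$.) When $|q_i-q_j|=\varepsilon$, the two disks collide elastically. Put $e_i=|v_i|^2/2$. The flow preserves the probability measure $\mu\propto e^{-\sum e_i}dq\,dv$.

With $q^1$ the coordinate along the channel and $\mathbb T=\mathbb R/\mathbb Z$, we observe
$$X^L(t)=(x_i,e_i)_{i\le N}=\big(q_i^1(L^2t)/L,\ e_i(L^2t)\big)_{i\le N}\in\mathbb T^N\times(0,\infty)^N .$$

#### 2.1.2. Interaction in the limit: the matching condition

The covariance matrix of one Lorentz particle,
$$\Sigma=\int_{-\infty}^\infty\int_M\omega\otimes(\omega\circ\phi_s)\,d\nu\,ds,$$
is positive definite [BSC91]. Put $\sigma^2=\Sigma_{11}$, $\partial_i=\partial/\partial x_i$ and $d\Pi=e^{-\sum e_i}dx\,de$. Define
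$$\mathcal L=\frac{\sigma^2}2\sum_i\sqrt{2e_i}\,\partial_i^2,\qquad \mathcal E(f)=\frac{\sigma^2}2\sum_i\int\sqrt{2e_i}\,|\partial_if|^2d\Pi .$$

**Definition 1.** Let $\mathcal F$ consist of the $f\in L^2(\Pi)$ with $\mathcal E(f)<\infty$ that satisfy the *matching condition*: for $i\ne j$, the trace of $f$ on $\{x_i=x_j\}$ depends on $e_i,e_j$ only through $e_i+e_j$. The form $(\mathcal E,\mathcal F)$ is closed and Markovian. The EED is the Markov process given by its semigroup $\mathsf P_t$.

Between meetings, the particles of the EED are Brownian motions with variances $\sigma^2|v_i|$. For $N=2$, the difference $x_1-x_2$ is a diffusion of Walsh type [W78]. Each of its excursions from $0$ carries a new energy share $\alpha=e_1/(e_1+e_2)$, chosen with weight $(\sqrt\alpha+\sqrt{1-\alpha})\,d\alpha$.

### 2.2. Main results

#### 2.2.1. Notations and conditions

**Conditions on the mechanical system**

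1. *(Scatterers) There are finitely many scatterers per cell. They have disjoint closures and smooth boundaries of positive curvature, and the horizon is finite.*
2. *(Diameter) $0<\varepsilon\le\varepsilon_0(Q)$, with $\varepsilon_0$ from Theorem 5. The diameter depends neither on $L$ nor on $N$.*
3. *(Channel) $H$ and $K=L/H$ are integers, and both grow faster than every power of $\log L$.*

Let $p_N$ be a probability density on $\mathbb T^N\times(0,\infty)^N$. We say that the disks *start from* $p_N$ if their initial law is proportional to $p_N(X^L(0))\,dq\,dv$.

#### 2.2.2. Joint diffusion

**Theorem 1.** *Fix $N$ and let the disks start from $p_N$. As $L\to\infty$, the finite dimensional distributions of $X^L$ converge to those of the EED with initial law $p_N\,dx\,de$.*

#### 2.2.3. Fourier's law

Put $D=\sigma^2\sqrt{\pi/8}$ and consider the system
$$\partial_t\rho=D\,\partial_x^2\big(\rho T^{1/2}\big),\qquad \partial_t(\rho T)=\tfrac32D\,\partial_x^2\big(\rho T^{3/2}\big).\tag{1}$$
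This is an energy-transport system (cf. [BD96]). If $j=-D\partial_x(\rho T^{1/2})$ is the particle current, then the energy current is
$$\tfrac32Tj-\tfrac32D\rho\sqrt T\,\partial_xT .$$
Thus Fourier's law holds with conductivity $\frac32D\rho\sqrt T$.

**Theorem 2.** *Let $(\bar\rho,\bar T)$ be a smooth positive solution of (1) on $[0,t_*]\times\mathbb T$ with $\int\bar\rho\,dx=1$. Let the disks start from densities $p_N\le C^N$ under which $N^{-1}\sum_i(1,e_i)\delta_{x_i}$ converges weakly in probability to $(\bar\rho,\bar\rho\bar T)(0,x)\,dx$. Then for every $t\le t_*$, continuous $\varphi$ and $\eta>0$,*
$$\lim_{N\to\infty}\limsup_{L\to\infty}\mathbb P\Big(\Big|\frac1N\sum_i\varphi(x_i)(1,e_i)-\int\varphi\,(\bar\rho,\bar\rho\bar T)(t,x)\,dx\Big|>\eta\Big)=0,$$
*where $(x_i,e_i)_i=X^L(t)$. Moreover, local equilibrium holds: for bounded continuous $\psi$,*
$$\lim_{N\to\infty}\lim_{L\to\infty}\int_0^{t_*}\mathbb E\Big|\frac1N\sum_i\varphi(x_i)\psi(e_i)-\iint\varphi(x)\psi(e)\,\frac{\bar\rho}{\bar T}\exp\Big(-\frac e{\bar T}\Big)de\,dx\Big|\,dt=0 .$$

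The hypotheses on $p_N$ hold for products of local Maxwellians.

### 2.3. Methods

#### 2.3.1. Small kicks

Put
$$\delta=\exp(-\log^2L),\qquad m=\lceil\log^9L\rceil .$$
Fix a smooth even probability density $\chi$ supported in the unit ball of $\mathbb R^3$. A *kick* adds to the position and the velocity angle of each disk an independent vector with density $\delta^{-3}\chi(\cdot/\delta)$. Speeds do not change. If the new configuration is not allowed, the process is killed.

**Theorem 3.** *Fix $N$ and $k$. Prescribe at most two kicks at each integer time of $[0,L^3]$, and at most $L^3$ observation times in this interval. The kicked and the true process, both started from $\mu$, can be coupled so that, with probability $1-O(L^{-k})$, the kicked process survives and the two states differ by at most $L^{-k}$ at all observation times.*

#### 2.3.2. Local limit theorem for a kicked Lorentz particle

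Let $S$ be the kick operator of one particle in $Q\times S^1$. Put $U_uF=F\circ\phi_u$ and $p=SU_uS$. All kernels are taken with respect to $\nu$.

**Theorem 4** (Local Limit Theorem). *Fix $\kappa>0$. Let $\kappa m\le u\le m/\kappa$ and $m^{60}\le n\le m^{400}$. Let $R$ be the kernel of $p^n(p^*)^n$ or of $(p^*)^np^n$. As $L\to\infty$,*
$$nu\,R(z,z')=g_{2\Sigma}\Big(\frac{q-q'}{\sqrt{nu}}\Big)+o(1),$$
*uniformly in $u,n$ and in $z,z'$ at distance at least $\delta$ from the scatterers. Here $g_{2\Sigma}$ is the centered Gaussian density with covariance $2\Sigma$.*

#### 2.3.3. Isolated collisions

Consider a collision with $q_1=q$ and $q_2=q+\varepsilon\mathbf n$, where $\mathbf n=(\cos\gamma,\sin\gamma)$. In the frame $(\mathbf n,\mathbf n^\perp)$, let the incoming and outgoing velocities be
$$\begin{aligned}v_1&=\lambda\big(\sqrt{1-\xi^2},\ \xi\big),& v_2&=\big(-\lambda\sqrt{\beta^2-\xi^2},\ w\big),\\ v_1'&=\lambda\big(-\sqrt{\beta^2-\xi^2},\ \xi\big),& v_2'&=\big(\lambda\sqrt{1-\xi^2},\ w\big).\end{aligned}\tag{2}$$
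Here $|\xi|\le1/4$, and $w>0$ is determined by $|v_1|^2+|v_2|^2=1$. The energy share of disk 1 changes from $\alpha=\lambda^2$ to $\alpha'=\beta^2\lambda^2$. Call $(\alpha,\alpha')$ *admissible* if $\frac12\le\beta\le2$ and $0<\alpha+\alpha'\le0.9$.

**Theorem 5.** *There are $\varepsilon_0,c>0$ and a ball $B_0\subset Q$ with the following property. Let $\varepsilon\le\varepsilon_0$, $q\in B_0$ and $\tau\ge1/c$, and let $(\alpha,\alpha')$ be admissible. Consider two disks in $Q$ undergoing the collision (2) at time $0$. For a set of $(\gamma,\xi)$ of measure at least $c/\tau$, they have no other mutual collision in $[-\tau,\tau]$, and*
$$|q_1(t)-q_2(t)|\ge c\sqrt{|t|}\qquad\text{for }1/c\le|t|\le\tau .$$

#### 2.3.4. Sketch of proof of the main results

1. Mutual collisions hardly change a test function that satisfies the matching condition. So limiting densities solve $\partial_tf=\mathcal Lf$ against such functions.
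2. By Theorem 3 we may insert kicks. The resulting Markov chain dissipates only a bounded amount of $L^2$ norm. Theorem 4 turns this into a bound on spatial gradients.
3. In a channel, this bound makes the density near a collision close to its macroscopic trace. The isolated collisions of Theorem 5 connect different energy shares and force the matching condition. The other, much more frequent, collision sequences need not be analyzed. Uniqueness in $\mathcal F$ then gives Theorem 1.
4. For Theorem 2 we estimate a weighted $H^{-1}$ distance to the solution of (1). The weight is chosen so that fast particles contribute with the good sign.

## 3. Proof of the Local Limit Theorem

We use the Fourier method, as for random walks with internal states [KSz83]. Facts 1–3 and the norm $\|\cdot\|_*$ are given in subsection A.1.

For $\theta\in[-\pi,\pi]^2$, let $\mathcal H_\theta$ be the space of functions with $b(q+\ell,\omega)=e^{i\theta\cdot\ell}b(q,\omega)$ for $\ell\in\mathbb Z^2$, with the norm $\|\cdot\|$ of $L^2(M)$. Let $p_\theta$ be the action of $p$ on it. Call a periodic function *tame* if $\|F\|_*\le\delta^{-C}$. Since $\sqrt m\gg\log(1/\delta)$, Fact 1 gives
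$$\int F\cdot G\circ\phi_s\,d\nu=\int F\,d\nu\int G\,d\nu+O(\delta)\qquad(F,G\text{ tame},\ s\ge cm).\tag{3}$$
In particular, uniformly in $z,z'$,
$$\sum_{\ell}p(z,z'+\ell)=S1(z)\,S1(z')+O(\delta).\tag{4}$$

The next lemma excludes approximate eigenfunctions, in the spirit of [D98].

**Lemma 1.** *If $|\theta|\ge u^{-3}$ and $L$ is large, then $\|p_\theta\|\le1-u^{-52}$.*

*Proof.* Expanding the square and using (3), we get for tame $F,G$
$$\Big\|F-\int F\,d\nu\Big\|\le\|F\circ\phi_u-G\|+C\delta^{1/2}.\tag{5}$$

Suppose the lemma fails, and put $\eta=u^{-26}$. Then there are $a,b\in\mathcal H_\theta$, images of unit vectors under $S$, with $\|b\circ\phi_u-a\|\le2\eta$ and $\|b\|\ge1-\eta$. Their Lipschitz norms are at most $\delta^{-C}$. By (5), $|a|$ and $|b|$ are within $C\eta$ of $1$ in $L^2$. Dividing by $\max(|a|,1)$ and $\max(|b|,1)$, we may assume $|a|,|b|\le1$, at the cost of errors $C\eta$.

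Let $s_0$ be smaller than the minimal free path, and let $0\le s\le s_0$. Apply (5) to $\bar b\cdot b\circ\phi_s$ and $\bar a\cdot a\circ\phi_s$. This gives
$$\|b\circ\phi_s-c_sb\|\le C\eta,\qquad c_s=\int\bar b\cdot b\circ\phi_s\,d\nu .$$

By Dirichlet's theorem there is $1\le k\le Cu^{18}$ with $k\theta\equiv\theta'\pmod{2\pi}$ and $|\theta'|\le u^{-9}$. The functions $F=b^ke^{-i\theta'\cdot q}$ and $G=a^ke^{-i\theta'\cdot q}$ are periodic and tame, and $\|F\circ\phi_u-G\|\le Cu^{-8}$. By (5), $F$ is within $Cu^{-8}$ of a constant of modulus one. Also $\|F\circ\phi_s-c_s^kF\|\le Cu^{-8}$. Hence $|c_s^k-1|\le Cu^{-8}$.

Since $c_s$ is continuous in $s$ and $c_0>0$, it stays near the root of unity $1$. Therefore
$$\|b\circ\phi_s-b\|\le Cu^{-8}$$
for $s\le s_0$, and by iteration for all bounded $s$.

On the collision space put $B(y)=s_0^{-1}\int_0^{s_0}b(\phi_sy)\,ds$. The last estimate gives $\|B\|\ge c$ and $\|B\circ\mathcal T-B\|\le Cu^{-8}$, where $\mathcal T$ is the collision map. So $|\langle B,B\circ\mathcal T^j\rangle|\ge c'$ for $j=\lfloor u^7\rfloor$. Fact 2 bounds the same quantity by $\delta^{-C}e^{-cu}\to0$, a contradiction. ∎

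*Proof of Theorem 4.* Let $|\theta|\le u^{-3}$, and let $Y$ be the displacement in time $u$. After conjugation by $e^{i\theta\cdot q}$, the operator $p_\theta$ acts on $L^2(M)$. By (4) it equals
$$\mathsf E+iV_1-\tfrac12V_2+O\big(|\theta|^3u^3+\delta^{1/2}\big),\qquad V_j=S(\theta\cdot Y)^jU_uS,$$
where $\mathsf E$ is the projection on constants.

By Fact 1, $|S(\omega\circ\phi_{\pm s})|\le\min(1,\delta^{-C}e^{-c\sqrt s})$. Hence, up to errors $O(\delta^{1/2})$,
$$\|V_11\|+\|V_1^*1\|\le C|\theta|\log^4L,\qquad\langle1,V_11\rangle=0,\qquad\langle1,V_21\rangle=u\,\theta\cdot\Sigma\theta+O(|\theta|^2).$$
Since $\log^8L=o(u)$, second order perturbation of $\mathsf E$ gives the leading eigenvalue
$$\lambda_\theta=1-\tfrac u2\,\theta\cdot\Sigma\theta+o(u|\theta|^2)+O(\delta^{1/2}).$$
The $n$-th power of the conjugated operator is $\lambda_\theta^n(\mathsf E+o(1))+O(2^{-n})$.

Now $R=(2\pi)^{-2}\int R_\theta\,d\theta$, where $R_\theta$ is the kernel on $\mathcal H_\theta$. Using (4) for the two outer factors, $|R_\theta(z,z')|\le4\|p_\theta^{n-1}\|^2$. By Lemma 1, the region $|\theta|\ge u^{-3}$ contributes $o(1/nu)$. In the remaining region the bound is $Ce^{-cnu|\theta|^2}+C2^{-n}$. For bounded $nu|\theta|^2$, (4) and the expansion give
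$$R_\theta(z,z')=e^{i\theta\cdot(q-q')}e^{-nu\,\theta\cdot\Sigma\theta}+o(1).$$
Dominated convergence finishes the proof. ∎

## 4. Proof of Theorem 1

Throughout this section $N$ is fixed. Under $\mu$, the law of $X^L(t)$ tends to $\Pi$ and is at most $C\Pi$. The initial density can therefore be approximated in $L^1(\Pi)$ by Lipschitz functions, and it suffices to treat the stationary process.

Fix $t_1\le\dots\le t_r<t_*$ and Lipschitz functions $\varphi_l$ with values in $[0,1]$. Put $A=\prod_l\varphi_l(X^L(t_l))$. We will identify the limit of the measures $\mathbb E_\mu[A;X^L(t)\in\cdot\,]$ for $t\in[t_r,t_*]$.

Let $\mathcal C$ be the set of functions in $\mathcal F$ that are smooth and compactly supported on $\mathbb T^N\times[0,\infty)^N$.

**Lemma 2.** *$\mathcal C$ is dense in $\mathcal F$.*

*Proof.* By truncation we may take $f\in\mathcal F$ bounded and vanishing for large total energy. The set where two of the hyperplanes $\{x_i=x_j\}$ meet has codimension two, hence zero capacity. Multiplication by functions of $x$ preserves matching. Using a cutoff and a partition of unity, we may thus assume that the support of $f$ meets only the hyperplane $\{x_1=x_2\}$.

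Let $\bar f$ be the average of $f$ over $\alpha\in[\frac13,\frac23]$ at fixed $e_1+e_2$. In this range both speeds are comparable to $\sqrt{e_1+e_2}$, so $\bar f\in\mathcal F$. The function $f-\bar f$ has zero trace. By the one-dimensional Poincaré inequality, used in $x_1$ and in $x_2$ separately, it is a limit in $\mathcal F$ of functions vanishing near the hyperplane.

So we may assume that $f$ is independent of $\alpha$ near the hyperplane. The translates $f(x+y,e+\zeta)$, with $y,\zeta$ small and all $\zeta_i\ge0$, keep this property and tend to $f$ in $\mathcal F$. Smooth averages of them belong to $\mathcal C$. ∎

**Lemma 3.** *For $\varphi\in\mathcal C$, uniformly in $t_r\le t\le t'\le t_*$,*
$$\mathbb E_\mu\Big[A\Big(\varphi(X^L(t'))-\varphi(X^L(t))-\int_t^{t'}\mathcal L\varphi(X^L(s))\,ds\Big)\Big]\to0 .$$

*Proof.* Under $\mu$, mutual collisions occur at mean rate $O(1/LH)$ in microscopic time. By matching, each changes $\varphi$ by $O(1/L)$. Their total contribution is $O(1/H)$.

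Between them, $\frac d{dt}\varphi=L\sum_i\partial_i\varphi\,v_i^1$, and speeds are bounded on the support of $\varphi$. The time interval $[t_r,t_r+L^{-4/3}]$ is therefore negligible. It suffices to show, uniformly for later $t$, that
$$L\,\mathbb E_\mu\big[A\,(\partial_i\varphi\,v_i^1)(t)\big]=\frac{\sigma^2}2\,\mathbb E_\mu\big[A\,(|v_i|\partial_i^2\varphi)(t)\big]+o(1).\tag{6}$$

Speeds $|v_i|\le CL^{-1/2}$ contribute $O(L^{-1/2})$. By a smooth partition of unity in $|v_i|$, split the rest of $\partial_i\varphi$ into $O(\log L)$ pieces $\psi_k$, supported where $|v_i|\asymp2^{-k}$.

Fix $k$ and put $\ell=2^km$, $s=L^2t$, $s_1=\lfloor s\rfloor-2\ell$ and $s_2=\lfloor s\rfloor-\ell$. By Theorem 3 we may insert kicks at $s_1$ and $s_2$. Next we suppress the mutual collisions during $[s_1,s]$. This changes the $k$-th term by at most
$$CL2^{-k}\cdot\frac{\ell}{LH}=\frac{Cm}H,$$
and these errors sum to $o(1)$. The disks now move independently, with constant energies. Evaluating at microscopic times, just before the kicks,
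$$\psi_k(s)=\psi_k(s_2)+\frac1L\sum_j\partial_j\psi_k(s_1)\big(q_j^1(s)-q_j^1(s_2)\big)+O(\ell^2/L^2).$$
Multiply by $LAv_i^1(s)$ and take expectations.

The event $|v_i|\asymp2^{-k}$ has probability $O(4^{-k})$, so the remainder contributes $O(m^2/L)$. By (3), the conditional mean of $v_i^1(s)$ given the history before the kick at $s_2$ is $O(\delta)$. This removes the first term and the terms with $j\ne i$.

For $j=i$, condition on the history before the kick at $s_1$. By (4), the state of disk $i$ modulo $\mathbb Z^2$ after the second kick has law $\nu$, up to an error whose mean is $O(\delta)$. So the conditional mean of $(q_i^1(s)-q_i^1(s_2))v_i^1(s)$ may be replaced by
$$|v_i|\int_0^{|v_i|(s-s_2)}\!\int\omega^1\cdot\omega^1\circ\phi_u\,d\nu\,du=|v_i|\big(\sigma^2/2+o(1)\big).$$
Finally, replacing $\partial_i\psi_k(s_1)$ by its value at $s$ costs $O(\ell/L)$. Summing over $k$ gives (6). ∎

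By Lemma 3, along a subsequence
$$\mathbb E_\mu[A\varphi(X^L(t))]\to\int f_t\varphi\,d\Pi\qquad(\varphi\in\mathcal C)$$
uniformly in $t$. Here $0\le f_t\le1$ and $\frac d{dt}\langle f_t,\varphi\rangle=\langle f_t,\mathcal L\varphi\rangle$. This equation would also hold without collisions. Their effect is contained in the next lemma.

**Lemma 4.** *$f\in L^2([t_r,t_*];\mathcal F)$.*

*Proof.* Write $a\preceq b$ if $a\le b\,(\log L)^C$ for large $L$. We restrict the energies to the set where all speeds lie in $[\kappa,1/\kappa]$, and let $\kappa\to0$ at the end.

*Step 1: dissipation.* Put $\tau_0=m^{61}$ and $\tau_1=\tau_0^5$. From time $\lceil L^2t_r\rceil+1$ on, alternate kicked and quiet phases of length $\tau_1$. A kicked phase consists of blocks "kick, flow for time $m$, kick". A quiet phase has no kicks.

Let $Z_s$ be this process, and let $g_s\in[0,1]$ be the density of $\mathbb E[A;Z_s\in\cdot\,]$ with respect to $\mu$. We set $g_s=0$ on overlapping configurations. Since $\mu$ is subinvariant, for $s<s'$
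$$\|g_s\|^2-\|g_{s'}\|^2\ge\mathbb E\big[(g_{s'}(Z_{s'})-g_s(Z_s))^2;\text{ survival}\big],\tag{7}$$
where on the right $Z_s$ has law $\mu$.

From now on, $s$ runs through the endpoints of the quiet phases. Let $D_s$ be $L^{-10}$ plus the decrease of $\|g\|^2$ over the adjacent kicked phase. The average of $D_s$ over $s$ is at most $C\tau_1/L^2$.

Freeze all energies and all disks except disk $i$, and regard $g_s$ as a function $G(z)$ of that disk. For $\tau\in\{\tau_0,\tau_1\}$ put $h=\sqrt{|v_i|\tau}$ and
$$\mathfrak D_i(z)=h^{-2}\int_{|q'-q|\le4h}|G(z)-G(z')|^2d\nu(z').$$
Let $\Omega_\tau$ be the set where all mutual distances exceed $\tau^2$. We claim that, for large $L$,
$$\int_{\Omega_\tau}\mathfrak D_i\,d\mu\le CD_s,\qquad C\text{ independent of }\kappa.\tag{8}$$

Indeed, disks at distances above $\tau^2/2$ move independently for time $\tau$. Suppose the kicked phase begins at $s$. Condition on the paths of the other disks, and write $G'$ for $g_{s+\tau}$ as a function of disk $i$. With $n=\tau/m$, and with $z,z'$ far from the other disks,
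$$\iint R(z,z')|G(z)-G(z')|^2\le4\iint p^n(z,y)|G(z)-G'(y)|^2 .$$
By Theorem 4, $R\ge c/h^2$ for $|q-q'|\le4h$. So (7) gives (8); killing and the $\delta$-neighborhoods of the scatterers contribute less than $L^{-10}$. If the kicked phase ends at $s$, use $(p^*)^np^n$ instead.

Let $G^h(q)$ be a smoothly weighted $\nu$-average of $G$ over the ball of radius $h$ about $q$. It is defined for all $q$, also inside the scatterers. By the Cauchy–Schwarz inequality, for any region $V$ with $2h$-neighborhood $V^+$,
$$\int_V|G-G^h|^2d\nu+h^2\int_V|\nabla G^h|^2dq\le C\int_{V^+}\mathfrak D_i\,d\nu.\tag{9}$$

*Step 2: the gradient.* Cut the channel into $K$ squares of side $H$. For $\mathbf a\in(\mathbb Z/K\mathbb Z)^N$, let $F_s(\mathbf a,e)$ be the mean of $g_s$ given that each disk $i$ lies in square $a_i$ and has energy $e_i$. As a function of $(s/L^2,\mathbf a/K,e)$, it converges weakly to $f$, by Theorem 3. This holds along the beginnings of the quiet phases, and also along their ends.

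Use (8) and (9) with $\tau=\tau_1$, and the Poincaré inequality on two adjacent squares. Averaging over $s$ and over $(\mathbf a/K,e)$ with respect to $\Pi$, we get
$$\operatorname{avg}\Big[\mathbf 1_{\rm sep}\,|v_i|\,K^2\,|F_s(\mathbf a+\mathbf 1_i,e)-F_s(\mathbf a,e)|^2\Big]\le C\,\frac{K^2H^2}{\tau_1}\cdot\frac{\tau_1}{L^2}=C.\tag{10}$$
Here $\mathbf 1_{\rm sep}$ requires the entries of $\mathbf a$, and those of $\mathbf a+\mathbf 1_i$, to be at least $3$ apart. The constant does not depend on $\kappa$. So $\int\mathcal E(f_t)\,dt<\infty$, provided that derivatives are taken off the hyperplanes $\{x_i=x_j\}$.

*Step 3: near a hyperplane.* Let $\mathbf b=(a_2,\dots,a_N)$ have entries at least $20$ apart. Let $\Lambda$ be the union of the $11$ squares centered at $a_2$. Consider the box of states in which disks 1 and 2 lie in $\Lambda$ and each disk $l\ge3$ lies in square $a_l$. Let $\bar F_s(\mathbf b,e)$ be the mean of $g_s$ over this box at energies $e$. Write $\langle\cdot\rangle$ for the normalized average over $s$, $\mathbf b$, $e$ and the box.

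These boxes, also when slightly enlarged, have bounded overlap and total measure of order $1/K$. So (8) with $\tau=\tau_0$ gives
$$\langle\mathbf 1_{\Omega_{\tau_0}}\mathfrak D_i\rangle\preceq K/L^2=1/(KH^2).$$

For disk 1, we can use (9) outside the ball of radius $2\tau_0^2$ about $q_2$. Inside this ball, redefine $G^h$ by an extension from the surrounding annulus, with values in $[0,1]$ and comparable Dirichlet integral. Then
$$\Big\langle\int_{\Lambda\setminus\text{ball}}|G-G^h|^2d\nu+\int_\Lambda|\nabla G^h|^2dq\Big\rangle\preceq\frac1K .$$
The same holds for disk 2, and, without a ball, for the other disks in their squares.

The variance on a product space is at most the sum of the mean variances in the single factors. So the Poincaré inequality gives
$$\langle|g_s-\bar F_s|^2\rangle\preceq K^{-1}+H^{-2},\tag{11}$$
where the last term accounts for the balls.

Next we use the planar inequality
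$$\int_{B\cap\Lambda}|\psi-\operatorname{mean}_\Lambda\psi|^2dq\le Cr^2\log H\int_\Lambda|\nabla\psi|^2dq$$
for balls $B$ of radius $r\ge1$. Applied to $G^h$ and combined with (11), it yields
$$\Big\langle\int_{q_1\in\Lambda,\ 2\tau_0^2\le|q_1-q_2|\le\tau_1^2}|g_s-\bar F_s|^2d\nu(z_1)\Big\rangle\preceq K^{-1}+H^{-2}.\tag{12}$$
By Condition 3, the left sides of (11) and (12) tend to zero.

Let $\bar f(t,x_2,\dots,x_N,e)$ be a weak limit of $\bar F_s$. By (11), $F_s$ at $a_1=a_2\pm4$ is close to $\bar F_s$ in mean square. Now telescope (10) from there to $x_1=x_2\pm y$. On sets where $x_2,\dots,x_N$ are well separated, the mean square distance between $f|_{x_1=x_2\pm y}$ and $\bar f$ is $O(y)$.

So both one-sided traces of $f$ on $\{x_1=x_2\}$ equal $\bar f$. In particular, $\bar f$ is the same for the beginnings and for the ends of the quiet phases. The argument applies to every pair of labels. Hence $f_t(\cdot,e)\in H^1(\mathbb T^N)$ for almost all $t,e$, and $\int\mathcal E(f_t)\,dt<\infty$.

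*Step 4: matching.* Let $[s,s+\tau_1]$ be a quiet phase. Consider the trajectories with the following properties:

- disks 1 and 2 collide in the middle third of the phase, with $q_1\in B_0+\mathbb Z^2$ in square $a_2$;
- after normalizing the pair's energy, this is one of the collisions of Theorem 5 with $\tau=C_\kappa\tau_1$;
- the other disks stay in their squares throughout the phase.

Each such trajectory has exactly one mutual collision, so it is counted once. Both of its endpoints lie in the domain of (12), because $\tau_0^2\ll\sqrt{\tau_1}$ and $\tau_1\ll H$.

The Liouville measure of these trajectories is the collision flux times the time element. The flux has a positive continuous density in the variables $(q,\gamma,\xi,e_1+e_2,\alpha,\alpha')$. The time interval has length $\tau_1/3$, and Theorem 5 supplies a factor $c/\tau_1$. Thus, in the normalization of (12), the marginal of these trajectories in $(\mathbf b,e,\alpha')$ is bounded below on compact admissible sets, uniformly in $L$.

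During a quiet phase, $g$ is constant along trajectories. Applying (12) at both ends, we find that
$$\bar F_s(\mathbf b,e)-\bar F_{s+\tau_1}(\mathbf b,e')\to0$$
in mean square, where $e'$ is $e$ with the share $\alpha$ replaced by $\alpha'$. Hence $\bar f$ takes the same value at almost every admissible pair of shares. Admissible pairs connect the interval $(0,0.55)$, so $\bar f$ is constant in $\alpha$ there. Exchanging the two disks gives the same on $(0.45,1)$. This is the matching condition. ∎

By Lemma 4 we may integrate by parts: $\frac d{dt}\langle f_t,\varphi\rangle=-\mathcal E(f_t,\varphi)$ for $\varphi\in\mathcal C$. By Lemma 2 this extends to all $\varphi\in\mathcal F$. Solutions in $L^2([t_r,t_*];\mathcal F)$ are unique, by the energy identity. Therefore $f_t=\mathsf P_{t-t_r}f_{t_r}$. Induction on $r$ identifies all finite dimensional limits and proves Theorem 1. ∎

## 5. Proof of Theorem 2

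By Theorem 1 it suffices to prove the assertions for the EED. We combine a one-block estimate (cf. [GPV88]) with an $H^{-1}$ method (cf. [CY92]).

Rescale time so that $D=1$. Then $\mathcal L=c_0\sum\sqrt{e_i}\,\partial_i^2$ with $c_0=2/\sqrt\pi$. System (1) becomes $\partial_t\bar u=\partial_x^2\Phi(\bar u)$, where
$$u=(\rho,\rho T),\qquad\Phi(u)=\big(\rho T^{1/2},\tfrac32\rho T^{3/2}\big).$$

The total energy is conserved. Conditioning on an event of probability $1-o(1)$, we may assume that $N^{-1}\sum e_i=\int\bar\rho\bar T\,dx+o(1)$ surely. The density $f_t$ with respect to $\Pi$ is then at most $C^N$. The entropy inequality for the symmetric semigroup gives
$$\int_0^{t_*}\mathcal E(\sqrt{f_t})\,dt\le CN.\tag{13}$$

Fix a large integer $k$. In this section $o(1)$ refers to $N\to\infty$ with $k$ fixed, and constants $c,C$ without subscript depend on neither. The *window* $I_x$ is the interval of length $k/N$ centered at $x$. Put $u_i=(1,e_i)$ and $F_i=c_0\sqrt{e_i}\,u_i$, and define
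$$u=(\rho,E)=\frac1k\sum_{x_i\in I_x}u_i,\qquad F=(P,W)=\frac1k\sum_{x_i\in I_x}F_i,\qquad T=E/\rho .$$
The deviation from local equilibrium is measured by
$$\Delta=\big|W-\tfrac32\rho T^{3/2}\big|+T\,\big|P-\rho T^{1/2}\big| .$$
We abbreviate $\mathbb E\int_0^{t_*}\int_{\mathbb T}(\cdot)\,dx\,dt$ by $[\![\,\cdot\,]\!]$.

**Lemma 5.** *For every $\rho_*>0$ there are $\epsilon_k\to0$ such that*
$$[\![(1+\rho)\Delta\,\mathbf 1_{\rho>\rho_*}]\!]\le\epsilon_k[\![(1+\rho)W]\!]+o(1).$$

*Proof.* Let $n=k\rho$ be the number of particles in the window $I$. The event $n>N/\sqrt{\log N}$ has probability at most $C^N(k/N)^{N/\sqrt{\log N}}$. The integrands are polynomially bounded in $N$, so we may discard this event.

Put $g=\sqrt{f_t}\in\mathcal F$. Let $\operatorname{Var}_{ij}$ and $\mathsf E_{ij}$ refer to the uniform law of $\alpha=e_i/(e_i+e_j)$. We claim that
$$\int_{I^2}\sqrt{e_i+e_j}\,\operatorname{Var}_{ij}g\le C|I|^2\int_{I^2}\mathsf E_{ij}\big(\sqrt{e_i}|\partial_ig|^2+\sqrt{e_j}|\partial_jg|^2\big).\tag{14}$$
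Indeed, the trace $\hat g(y)$ at $x_i=x_j=y$ does not depend on $\alpha$. For $\alpha\ge\frac13$, moving $x_i$ compares $g$ with $\hat g(x_j)$. For $\alpha\le\frac23$, moving $x_j$ compares $g$ with $\hat g(x_i)$. The common range compares $\hat g(x_i)$ with $\hat g(x_j)$. In each case the moving particle holds at least a third of the pair's energy, which proves (14).

Let $S$ be a set of $n_0=\lfloor\rho_*k\rfloor$ particles of the window, with mean energy $T_S$. Let $\mathsf E_S$ and $\operatorname{Var}_S$ refer to the uniform law of their energies, given the sum. The chain on the unit simplex which resamples pairs at rates $\sqrt{e_i+e_j}$ satisfies Doeblin's condition. To see this, let the most energetic particle pass at least half of its energy to the first one. Then let the first one meet all the others, leaving each an energy in $(0,\frac14n_0^{-2})$. So the chain has a spectral gap. By scaling and (14),
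$$\int_{I^S}T_S^{1/2}\operatorname{Var}_Sg\le\frac{C_k}{N^2}\int_{I^S}\sum_{i\in S}\mathsf E_S\big(\sqrt{e_i}|\partial_ig|^2\big).\tag{15}$$

Put
$$h_S=\rho\Big|\frac{c_0}{n_0}\sum_Se_i^{3/2}-\frac32T_S^{3/2}\Big|+\rho T\Big|\frac{c_0}{n_0}\sum_Se_i^{1/2}-T_S^{1/2}\Big| .$$
By the law of large numbers, $\mathsf E_Sh_S\le\epsilon_k\rho T_S^{1/2}(T_S+T)$ with $\epsilon_k\to0$. The average of this bound over $S$ is at most $C\epsilon_kW$. Since the total energy is $O(N)$, we also have $h_S\le C_kN\rho T_S^{1/2}$. Now use
$$\mathsf E_S(h_Sg^2)\le2\,\mathsf E_Sh_S\,\mathsf E_Sg^2+2\sup h_S\operatorname{Var}_Sg .$$
Multiply by $1+\rho$, average over $S$, and integrate. A given particle of the window belongs to a fraction $n_0/n$ of the sets $S$, and it lies in $I_x$ for a set of $x$ of length $k/N$. By (15) and (13), the variance term contributes at most
$$C_k\cdot\frac N{\sqrt{\log N}}\cdot N\cdot\frac1{N^2}\cdot\frac1N\int_0^{t_*}\mathcal E(g)\,dt=o(1).$$

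It remains to compare $T_S$ with $T$. The von Bahr–Esseen inequality holds for sampling without replacement, by Hoeffding's convex comparison. It gives
$$\rho\operatorname{avg}_S|T_S-T|^{3/2}\le Cn_0^{-1/2}W.\tag{16}$$
Since $\rho T^{3/2}\le CW$, it follows that $\Delta\le\operatorname{avg}_Sh_S+Cn_0^{-1/3}W$. Enlarging $\epsilon_k$ finishes the proof. ∎

Our weight is the positive definite matrix
$$\mathbf A(t,x)=\begin{pmatrix}16\bar T^2&-12\bar T\\-12\bar T&10\end{pmatrix}.$$
Put $w=u-\bar u$, $J=F-\Phi(\bar u)$ and
$$\Gamma=\langle\mathbf Aw,J\rangle-\frac1{k^2}\sum_{x_i\in I_x}\langle\mathbf Au_i,F_i\rangle,\qquad\Xi=(1+\rho)(1+W).$$

Let $\eta=\max(\epsilon_k^{1/2},k^{-1/3})$. Call a window *sparse* if $\rho\le\rho_*$. Any other window is *good* if $\Delta\le\eta W$, and *bad* otherwise. Put $\mathfrak d=\min(|w|^2,1)\,\Xi$ on good windows and $\mathfrak d=\Xi$ on the rest. From the definitions,
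$$\Xi\le C(1+\mathfrak d),\qquad|J|\le C\big(\sqrt{\mathfrak d}+\mathfrak d+\eta\big).\tag{17}$$

**Lemma 6.** *If $\rho_*$ is small and $k$ is large, then*
$$\Gamma\ge c\,\mathfrak d-C\eta-C\eta^{-1}(1+\rho)\Delta\,\mathbf 1_{\rho>\rho_*}.$$

*Proof.* By scaling we may take $\bar\rho=\bar T=1$. The part of $\Gamma$ that is quadratic in the particles is a sum over $i\ne j$. Dropping its positive terms and using $EP\le\rho W$, we get
$$\Gamma\ge1+2\rho+2W-3E-4P-24\rho W .$$
Young's inequality gives both $3E+4P\le W+C\rho$ and $3E+4P\le\rho+CW$. The first bound shows that $\Gamma\ge c\,\Xi$ on sparse windows. The second shows that $\Gamma\ge\Xi-C(1+\rho)W$ always. This settles the bad windows, where $W<\Delta/\eta$.

For good windows put $y=\sqrt T$. Multiplying out,
$$\begin{aligned}\langle\mathbf Aw,\Phi(u)-\Phi(\bar u)\rangle&=(\rho-1)(\rho y-1)+3\rho(y-1)^2(y+1)+15\rho^2y(y^2-1)^2\\&\ge(\rho\sqrt y-1)^2+2\rho(y-1)^2(y+1)+15\rho^2y(y^2-1)^2 .\end{aligned}$$
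Treating $|y-1|\ge\frac12$ and $|y-1|<\frac12$ separately, we see that this is at least $c\min(|w|^2,1)\,\Xi^+$, where
$$\Xi^+=1+\rho(1+y^3)+\rho^2y(1+y^4)\ge c\,\Xi .$$

On a good window, the components of $F$ and $\Phi(u)$ agree up to factors $1+O(\eta)$. So replacing $\Phi(u)$ by $F$ costs $C\eta\,\Xi^+$. Also $\max e_i\le Cn^{2/3}T$, so the diagonal sum in $\Gamma$ is at most $Cn^{-1/3}(\rho P+EW)\le C\eta\,\Xi^+$. Hence
$$\Gamma\ge\big(c\min(|w|^2,1)-C\eta\big)\Xi^+ .$$
Since $\Xi^+$ is bounded when $|w|$ is small, the lemma follows. ∎

The spatial mean $w_0=\int w\,dx$ is conserved and is $o(1)$. Let $\Psi$ be the primitive of $w-w_0$ with zero mean, and put
$$\mathcal Q=\int\langle\mathbf A\Psi,\Psi\rangle\,dx .$$
This function is $C^2$ in the positions. It satisfies the matching condition, since it depends only on the empirical measures of mass and energy. Therefore $\frac d{dt}\mathbb E\,\Theta(\mathcal Q)=\mathbb E(\partial_t+\mathcal L)\Theta(\mathcal Q)$ for smooth $\Theta$.

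We have $(\partial_t+\mathcal L)\Psi=\partial_xJ$ and $\partial_i\Psi=N^{-1}u_i(1-\iota_i)$, where $\iota_i(x)=\frac Nk\mathbf 1_{x_i\in I_x}$. Integrating by parts,
$$\begin{aligned}(\partial_t+\mathcal L)\mathcal Q={}&-2\int\Gamma+\int\langle\partial_t\mathbf A\,\Psi,\Psi\rangle+2\int\langle\mathbf Aw_0-\partial_x\mathbf A\,\Psi,J\rangle\\&+\frac{2c_0}{N^2}\sum_i\sqrt{e_i}\int\langle\mathbf Au_i,u_i\rangle(1-2\iota_i).\end{aligned}\tag{18}$$
The terms with $\iota_i^2$ have produced the diagonal sum in $\Gamma$. The last integral equals $-10e_i^2+O(1+e_i)\le C$. So the last line is at most $C/N$.

First apply (18) with $\bar u$ replaced by the constant solution having the same mass and energy. Then $\mathbf A$ is constant. Since $\mathcal Q$ is bounded, Lemmas 5 and 6 and (17) give
$$c[\![\mathfrak d]\!]\le C+(C\eta+o(1))[\![1+\mathfrak d]\!].$$
For large $k$ and $N$ this yields $[\![\Xi]\!]\le C$. By Lemma 5,
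$$\eta^{-1}[\![(1+\rho)\Delta\mathbf 1_{\rho>\rho_*}]\!]\le C\eta+o(1).\tag{19}$$

Return to the given solution. The function $\Psi$ is bounded, and the derivatives of its components are bounded below. Hence $\|\Psi\|_\infty\le C\mathcal Q^{1/3}$. By (17), there is $y_0>0$ such that on $\{\mathcal Q\le y_0\}$ the term with $J$ in (18) is at most $c\int\mathfrak d+C\mathcal Q+C\eta+o(1)$, with $c$ from Lemma 6.

Take $\Theta$ concave and nondecreasing, equal to the identity near $0$ and constant beyond $y_0$. Then $\mathcal L\Theta(\mathcal Q)\le\Theta'(\mathcal Q)\mathcal L\mathcal Q$ and $y\Theta'(y)\le\Theta(y)$. From (18), Lemma 6 and (19),
$$\mathbb E\,\Theta(\mathcal Q_t)+c\,\mathbb E\int_0^t\Theta'(\mathcal Q_s)\int\mathfrak d\,dx\,ds\le\mathbb E\,\Theta(\mathcal Q_0)+C\int_0^t\mathbb E\,\Theta(\mathcal Q_s)\,ds+C\eta+o(1).$$
By assumption $\mathbb E\,\Theta(\mathcal Q_0)=o(1)$. Gronwall's lemma shows that the left side tends to zero as $N\to\infty$ and then $k\to\infty$. This proves the first assertion of Theorem 2.

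It also shows that $\mathfrak d\to0$ in measure with respect to $d\mathbb P\,dx\,dt$. So most windows are good and have $u$ close to $\bar u$. By Scheffé's lemma, $\rho\to\bar\rho$ in $L^1$. Now repeat the proof of Lemma 5, without the factor $1+\rho$, for
$$h_S=\rho T_S^{1/2}\Big|\frac1{n_0}\sum_S\psi(e_i)-\int_0^\infty\psi(T_Sy)e^{-y}dy\Big| .$$
It gives $[\![\mathbf 1_{\rho>\rho_*}\operatorname{avg}_Sh_S]\!]\to0$. By (16), $T_S$ is close to $\bar T$ for most $S$ in most windows. This proves local equilibrium. ∎

## 6. Remarks

1. The Jacobian of $\Phi$ has eigenvalues $2\sqrt T$ and $\frac34\sqrt T$. So (1) is parabolic, and every smooth positive initial profile has a smooth positive solution for some time. Theorem 2 holds as long as this solution exists.
2. By a diagonal argument, Theorem 2 also holds in a single limit in which $N\to\infty$ slowly enough with $L$. We give no rate. Positive density is not covered, and neither is the problem of two disks in the whole plane posed in [PSz12].
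3. The lower bound on $H$ makes the displacement during collisions negligible in Lemma 3. The lower bound on $L/H$ makes disks that pass each other collide many times. Some such bound is necessary: for $H=L$, a fixed number of disks is unlikely to collide at all by time $L^2$.
4. The smallness of $\varepsilon$ is needed only for Theorem 5. Once the table $Q$ of the centers is given, the limits do not depend on $\varepsilon$.

## Appendix A. Proof of the results on kicks and isolated collisions

### A.1. Preparatory facts

All three facts concern one Lorentz particle under Condition 1. For functions on $M$ put
$$\|F\|_*=\sup|F|+\sup_{r>0}r^{-1/4}\int\operatorname{osc}_{B(z,r)}F\,d\nu(z).$$
This norm is submultiplicative. For Lipschitz $F$ and $s$ below the minimal free path, $\|F\circ\phi_s\|_*\le C\|F\|_{\rm Lip}$.

**Fact 1** ([C07]). $\ \big|\int F\cdot G\circ\phi_s\,d\nu-\int F\,d\nu\int G\,d\nu\big|\le C\|F\|_*\|G\|_*e^{-c\sqrt{|s|}}$.

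**Fact 2** ([SzV04], [DPZ20, Section 3]). *Let $\theta\in[-\pi,\pi]^2$. Let $B$ be a Lipschitz function on the collision space of $Q$ with $B(y+\ell)=e^{i\theta\cdot\ell}B(y)$. With the inner product taken over one cell,*
$$|\langle B,B\circ\mathcal T^j\rangle|\le C\|B\|_{\rm Lip}^2\,e^{-c|\theta|^2j}.$$

This is the spectral estimate for the twisted transfer operator on which the local limit theorem for the collision map rests.

Call a smooth curve of phase points a *front* if it reaches its first scatterer transversally, as an unstable curve. We use only families of fronts with uniform bounds. A front splits into at most $C^j$ arcs on each of which the first $j$ scatterers are constant (cf. [CM06]).

**Fact 3** ([C06], [DN16, Lemmas 1 and 4]). *There is $C_0$ with the following property. Let the initial point be uniform on an arc of a front of length at least $e^{-s/C_0}$. Then $(q(st)/\sqrt s)_{1\le t\le2}$ can be coupled to $\zeta+\mathsf B(t-\frac12)$, where $\mathsf B$ is a Brownian motion with covariance $\Sigma$ and $\zeta$ is independent of $\mathsf B$. The uniform distance between the two tends to zero in probability as $s\to\infty$, uniformly in the arc.*

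This combines the growth lemma with the invariance principle for standard pairs. After $cs$ collisions, which take time less than $s/2$, the arc has become a proper standard family. The invariance principle is then applied on each of its curves that is not too short.

### A.2. Small kicks

*Proof of Theorem 3.* Lift the system to $\mathbb R^{2N}$. It is a billiard outside convex cylinders, which we call walls. Wherever two walls meet, their normals are uniformly linearly independent.

Let $\eta=L^{-k'}$ with $k'$ a large integer, and put $h=\eta^3$. Call an orbit on $[0,2L^3]$ *regular* if $|v|<L$ and:

- (i) it is never within $\eta$ of two walls;
- (ii) it is never within $\eta$ of a wall with normal velocity at most $\eta$ in modulus;
- (iii) its distance from the walls exceeds $\eta^4$ at the times $jh$, and $\eta$ at the observation times.

The sets forbidden in (i) and (ii), with $\eta$ doubled, have measure at most $L^C\eta^2$. An orbit which enters one of the original sets spends time at least $\eta L^{-C}$ in their doubled union. Condition (iii) is handled by a union bound. So irregular orbits have probability at most $L^C\eta$, with $C$ independent of $k'$.

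Let $\mathsf F$ be the time-$h$ map, and let $z_j=(q_j,v_j)$, $0\le j\le n=2L^3/h$, be a regular orbit. By (i) and convexity, each step contains at most one collision. By (ii) and (iii), $\mathsf F$ is smooth on the ball of radius $\eta^C$ about $z_j$, with $C^2$ norm at most $\eta^{-C}$.

Fix the values of the kicks. They are volume preserving affine maps $\mathsf R_j$, within $CL\delta$ of the identity. On sequences $\mathbf z'=(z_j')$ near $\mathbf z$ define
$$\mathsf G(\mathbf z')=\big(q_0',\ q_n',\ (z_{j+1}'-\mathsf F\mathsf R_jz_j')_{j<n}\big).$$
Let $\mathsf G_0$ be the same map without kicks. We claim that
$$\|D\mathsf G_0(\mathbf z)^{-1}\|\le\eta^{-C}.\tag{20}$$

Take a tangent sequence of maximum norm $X$ whose image has $\ell^1$ norm $Y$. Interpolate it by the linearized flow, obtaining variations $(a(t),b(t))$ of position and velocity. In free flight, $\frac d{dt}(a\cdot b)=|b|^2$. At a collision, $|a|$ is preserved and $a\cdot b$ does not decrease, because the walls are convex. The jumps at the grid times and the values of $a$ at the two ends have total size at most $CY$. Hence
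$$\int|b|^2dt\le CY(X+Y).$$
By (iii), $b$ is constant for a time $\eta^5$ next to each grid time. Moreover $|a|\le CY+\int|b|\,dt$. Thus $X^2\le\eta^{-C}Y(X+Y)$, which proves (20).

Recall that $\delta$ is smaller than every power of $\eta$. By the inverse function theorem, the equation $\mathsf G(\mathbf z')=\mathsf G_0(\mathbf z)$ has exactly one solution within distance $\eta^{C'}$ of $\mathbf z$. This solution lies within $\eta^{-C}\delta$ of $\mathbf z$. It is a surviving kicked orbit with the same initial and final positions.

The map $z_0\mapsto z_0'$ is injective, because $\mathsf G_0$ is injective on balls of radius $\eta^{C'}$. Its Jacobian is
$$\det D\mathsf G_0(\mathbf z)/\det D\mathsf G(\mathbf z'),$$
since each determinant equals, up to a fixed sign, that of the corresponding map $z_0\mapsto(q_0,q_n)$. By (20) and $n\le\eta^{-C}$, this ratio is $1+O(\eta^{-C}\delta)$. The same is true of the ratio of the Gibbs densities.

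So the image of $\mu$, restricted to the regular orbits, is within $L^C\eta$ of $\mu$ in total variation. This gives the coupling for every value of the kicks. By (iii), closeness extends to the observation times. It remains to take $k'$ large. ∎

### A.3. Isolated collisions

*Proof of Theorem 5.* Fix a closed ball $B_0$ in the interior of $Q$. The parameters $(q,\lambda,\beta)$ form a compact set if we include $\lambda=0$. So it suffices to work near one parameter value and for small $\varepsilon$.

*Legs.* Follow each disk forward and backward from the collision, ignoring the other disk. This gives four *legs*. By (2), the angles of $v_1$ and $v_1'$ are $\gamma+\arcsin\xi$ and $\gamma+\pi-\arcsin(\xi/\beta)$. Those of $v_2$ and $v_2'$ are $\gamma$ plus even functions of $\xi$.

Choose a small closed square $U$ of parameters $(\gamma,\xi)$, centered at a point with $\xi=0$, on which all four directions meet their first scatterers transversally. Let $\mathbb P$ be the uniform law on $U$. Call a curve in $U$ a *sweep* if the angle of $v_1$, or that of $v_1'$, is constant on it. Along a sweep, one leg of disk 1 is fixed. For small $\varepsilon$, the other three legs issue from fronts.

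A billiard path minimizes length among the polygonal paths with the same endpoints that touch the same convex scatterers in the same order. So trajectories from $B_0$ with the same speed and the same scatterers stay at bounded distance from each other. We can therefore replace each leg $y$ by a *rounded* leg $\hat y$, at bounded distance from it, whose part up to path length $s$ depends only on the first $C(s+1)$ scatterers.

*Bad events.* The following definitions are made for both time directions. For dyadic $s$ put
$$Y_s(t)=\frac{\hat y_1(st)-\hat y_1(s)}{\sqrt s},\qquad1\le t\le2 .$$
Let $\mathsf B$ be an independent Brownian motion with covariance $|v_2|\Sigma$. Call $Y_s$ *thin* if the $3r$-neighborhood of the range of $\mathsf B-Y_s$ has mean area at most $\eta$, the mean being over $\mathsf B$. Planar Brownian paths have zero area. So, given $\eta$, we can fix $r$ so small that the $4r$-neighborhood of a Brownian path of unit duration and covariance at most $2\Sigma$ has mean area at most $\eta^2$.

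Take $s_1$ large and then $s_2\gg s_1^2/r^2$. For dyadic $s\ge s_2$ define the events:

- (a) $Y_s$ is thin, but $|\hat y_1-\hat y_2|\le r\sqrt s$ at some time in $[s,2s]$. This event has *depth* $s$.
- (b) $Y_s$ is not thin. This event has depth $\lambda s$. It is empty if $\lambda s<s_1$, since then $|Y_s|\le r$.

It remains to treat times up to $2s_2$. Before some time $t_0>0$ no leg meets a scatterer, so the disks move apart. At the central parameter value and with $\varepsilon=0$, let $Z\subset U$ be the compact set where two legs of the same time direction meet at a time in $[t_0,2s_2]$.

Apart from countably many grazing directions, the map from time and the two initial angles to $y_1-y_2$ is piecewise a submersion at its zeros. Indeed, there are no conjugate points, so the rank could drop only if both positions and both velocities coincided. The initial velocities would then be equal, which they are not. Hence $Z$ lies in countably many smooth curves.

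Cover $Z$ by finitely many open squares with sides $r_l\le e^{-s_1}$ and $\sum r_l^{3/2}\le1$. By continuity, for nearby parameters and small $\varepsilon$ there is no recollision up to time $2s_2$ outside these squares. So we add:

- (c) $(\gamma,\xi)$ lies in the $l$-th square. This event has depth $\log(1/r_l)$.

*Avoiding the bad events.* We argue as in the Lovász local lemma. Let $G_j$ be the event that no bad event of depth below $2^j$ occurs, and put $p_j=\mathbb P(G_j)$. The set $G_j$ meets each sweep in at most $e^{C2^j}$ arcs. Those shorter than $e^{-(C+1)2^j}$ have total length at most $e^{-2^j}$.

On the other arcs, Fact 3 applies at depth $2^{j+j_0}$. Here $j_0$ is a constant independent of $\eta$.

For an event (a), use the sweeps on which the relevant leg of disk 1 is fixed. Since $\mathsf B(\frac12)$ has a bounded density and $Y_s$ is thin, the conditional probability on each arc is at most $C\eta$, provided $s_1$ is large. For an event (b), use the other sweeps. Fact 3 and Markov's inequality again give $C\eta$. The events (c) of depth at least $s$ have total probability at most $Ce^{-s/2}$.

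There are boundedly many events (a) and (b) with depth in a given dyadic interval. Hence
$$p_j-p_{j+1}\le C\eta\,p_{j-j_0}+C\exp(-2^{j-j_0}),\qquad p_j=1\ \text{ for }2^j\le s_1 .$$
Choose $\eta$ with $C\eta2^{j_0}\le\frac14$, and then $s_1$ large. Induction gives $p_{j+1}\ge p_j/2$, so $p_j\ge2^{-j}$.

Take $2^j$ between $2\tau$ and $4\tau$, and remove from $G_j$ the remaining squares (c). A set of probability at least $c/\tau$ is left. On it there is no recollision up to time $2s_2$, and $|y_1-y_2|\ge r\sqrt{t/2}-C$ for $2s_2\le t\le\tau$. So the legs form a true trajectory with the asserted properties. ∎
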